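# The stationary rotor walk in the plane has diffusive scale but does not converge to SLE₈

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the clockwise rotor walk on the square lattice, started from the uniform spanning tree directed towards the walker. Its expected winding angle on leaving the disc of radius $R$ is $\log R+O(1)$. No scaling limit of the walk is mirror symmetric, so it does not converge to SLE₈. Its mean-square displacement is $t^{1+o(1)}$, which confirms the exponent in the diffusion law of Poghosyan and Priezzhev.

## 1. Introduction

In a rotor walk on the square lattice, each vertex has a rotor pointing to a neighbour. The walker turns the rotor at its position by 90° clockwise and then follows it. Let $T$ be the uniform spanning tree (UST) of the lattice. Point every rotor along $T$ towards the starting vertex $o$, and give $o$ an independent uniform rotor. We call the resulting walk $X$ the *stationary rotor walk*.

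### Previous work

Chan, Greco, Levine and Li [3, Theorem 1.1] proved that the rotor configuration seen from this walker is stationary. Their invariance principle requires a martingale walk and does not apply to $X$. For independent uniform rotors, Bou-Rabee and Peres [2] proved recurrence and a shape theorem at scale $t^{1/3}$. The stationary walk is in a different regime, since it uses each directed edge at most once. We address two questions about it.

*Is the scaling limit SLE₈?* Whenever the rotors form a clockwise cycle through the walker, the walker fills its interior [5, 12]. Thus $X$ resembles the contour of $T$, which converges to SLE₈ [8, 4], and it has been conjectured that $X$ has the same limit. I recall this conjecture being attributed to R. Kenyon in connection with [3], but have not verified a printed statement.

*Is the walk diffusive?* Poghosyan and Priezzhev [11] gave a heuristic argument that the mean-square displacement is linear in $t$, and measured about $0.83\,t$ on a large torus. They observed that counting edges forces the walk to travel distance at least $c\sqrt t$. I know of no earlier upper bound on the displacement exponent below the trivial value 1.

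### Results

Put the origin at the centre of the face to the right of the initial rotor at $o$. Identify faces with their centres, which form $\mathbb Z^2$. Let $B_R=\{|z|<R\}$, and interpolate $X$ linearly.

A *scaling limit* is a random unbounded continuous curve $\eta:[0,\infty)\to\mathbb C$ with the following property. For some $\delta_j\to0$, copies of $\delta_jX$ can be coupled with $\eta$ and reparametrized so that they converge to $\eta$ locally uniformly, almost surely. This includes every subsequential weak limit of $(n^{-1/2}X_{nt})_{t\ge0}$.

**Theorem 1.** No scaling limit of $X$ has a law invariant under reflection in a line through $0$. In particular, $X$ does not converge to SLE₈, even along a subsequence or after a time change.

This covers both the forward half of whole-plane space-filling SLE₈ and whole-plane SLE₈ from $0$ to $\infty$, since both are mirror symmetric.

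Let $\theta_X(R)$ be the change of argument of $X$ until it first reaches $\partial B_R$.

**Theorem 2.** For $R\ge1$, $\ \mathbb E\,\theta_X(R)=\log R+O(1)$.

**Theorem 3.** For all integers $t\ge2$ and all $\lambda\ge2$,
$$ct\le \mathbb E|X_t-X_0|^2\le Ct(\log t)^5,\qquad \mathbb P\big(\operatorname{diam}X[0,t]\ge\lambda\sqrt t\big)\le \frac{C}{\sqrt{\log\lambda}}.$$

Here $c,C$ are positive absolute constants that may change from line to line. I do not prove that a scaling limit exists, and I do not remove the factor $(\log t)^5$.

### Method

We use the description of the total chain of a locally Markov walk by Kaiser, Levine and Sava-Huss [6], which extends the rotor theory of [5]. Its recurrent states are spanning unicycles with the walker on the cycle. Time reversal moves the walker backwards along the cycle, and the stationary weight does not depend on where on the cycle the walker sits.

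We follow the cycles that surround the origin. Occasionally the walker sits exactly where the infinite branch of $T$ meets such a cycle. We call this a *lap*. Each lap gives the walk one more counterclockwise turn than the branch. The uniformity in the walker's position gives the mean number of laps exactly, and a capacity estimate shows that laps occur with high probability.

## 2. Tools

We use Wilson's algorithm, planar duality, and the Markov and monotonicity properties of the UST [10]. The tree $T$ is one-ended and is the local limit of the USTs $T_\Lambda$ of boxes $\Lambda$. Its dual $T^*$ is a UST on the faces.

**Tree paths.** By Barlow and Masson [1, Theorem 1.1 and Lemma 2.1], for $r,R\ge1$,
$$\mathbb P(\text{some $T$-path between vertices of $B_r$ leaves }B_R)\le C(r/R)^c.\tag{1}$$
The same holds for $T^*$.

**Potential theory** [7, Chapters 4 and 6]. Let $G_A$ be the inverse of the graph Laplacian with zero boundary values on $A$. Let $a$ be the potential kernel, normalized so that $a(0)=0$ and $a(z)=\frac1{2\pi}\log|z|+O(1)$. For a finite nonempty set $A$, the limits
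$$g_A(v)=\lim_{z\to\infty}G_A(z,v),\qquad \operatorname{cap}A=\lim_{z\to\infty}\big(G_{\{o\}}(z,z)-G_A(z,z)\big)$$
exist. The function $g_A$ is nonnegative, zero on $A$ and harmonic elsewhere. Also $G_{\{o\}}(z,z)=2a(z-o)$. For connected $A$,
$$\operatorname{cap}A=\tfrac1{2\pi}\log(1+\operatorname{diam}A)+O(1).\tag{2}$$

**Two-component forests.** Take a finite connected graph with $A$ contracted to one vertex, and let $\tau$ be its number of spanning trees. In a spanning forest with two components, call the component avoiding $A$ *free*. By the matrix-tree theorem, $\tau G_A(x,y)$ counts the forests whose free component contains $x$ and $y$.

Given a vertex set $V$, let $A'$ be the union of $A$ and the UST paths from $V$ to $A$. Then
$$G_A(z,z)-\mathbb E\,G_{A'}(z,z)=\frac{\#\{\text{forests whose free component contains $z$ and meets }V\}}{\tau}\le\sum_{v\in V}G_A(z,v).\tag{3}$$
To see this, classify the forests whose free component contains $z$ and avoids $V$ by their paths from $V$ to $A$. Their number is $\tau\,\mathbb E\,G_{A'}(z,z)$.

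**Domination** [9, Theorem 6.2]. If one subspace of $\mathbb R^E$ is contained in another, their determinantal measures can be coupled so that the first random set is contained in the second.

## 3. The growing cycles

A *state* consists of a walker position $x$ and rotors such that the rotors off $x$ form a one-ended spanning tree $S$ directed towards $x$. A state has a unique directed cycle, which contains $x$. A step takes states to states. It is injective, because the previous position is the walker's predecessor on the cycle.

For a simple cycle $\gamma$, let $\operatorname{int}\gamma$ be the set of faces it surrounds. Let $H(\gamma)$ be the subgraph lying on or inside it.

Let $f$ be the face to the right of the rotor at $x$. List its vertices counterclockwise as $x=v_0,v_1,v_2,v_3,v_4=v_0$. The rotor at $x$ points to $v_3$, and the next step is $v_0\to v_1$.

The dual tree $S^*$ is one-ended. Behind each side of $f$ that is not in $S$ lies one component of $S^*-f$, and exactly one of these components is infinite. When the tree is $S$ and the walker steps from $v_{i-1}$ to $v_i$, there are three cases.

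- **(A)** The side belongs to $S$. The new cycle has length two, the rotor at $v_i$ points to $v_{i-1}$, and the tree is still $S$.
- **(B)** A finite component lies behind the side. The new cycle is its clockwise boundary.
- **(C)** The infinite component lies behind the side. The new cycle is counterclockwise and surrounds exactly the faces outside that component.

The next lemma is known [5, 12]. The induction follows [11].

**Lemma 4 (filling).** If the cycle $\gamma$ of a state is clockwise, then in the next $4|\operatorname{int}\gamma|$ steps the walker traverses once each directed edge whose left face is in $\operatorname{int}\gamma$. It ends where it began, with $\gamma$ reversed and all other rotors restored.

*Proof.* Use induction on $|\operatorname{int}\gamma|$. The face $f$ is inside $\gamma$, the infinite component lies behind $v_3v_0$, and the finite components partition $\operatorname{int}\gamma\setminus\{f\}$.

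After a step of type (B), the walker fills the corresponding component, by induction. It is then at $v_i$, its rotor points to $v_{i-1}$, and the tree is $S$, just as after a step of type (A). In both cases its next step follows the next side of $f$.

So the walker goes round $f$ and finally steps from $v_3$ to $v_0$. The rotors are now $S$ directed towards $v_3$, together with $v_3\to v_0$. This is the asserted state. ∎

Set $n_0=0$, $H_0=\{o\}$ and $\operatorname{int}\gamma_0=\emptyset$. Let $f_k$ be the face $f$ at time $n_k$, so $f_0=0$. From time $n_k$, the walker goes round $f_k$, filling finite components, until it takes the side of type (C). Let $n_{k+1}$ be the time just after that step. For $k\ge1$, let $\gamma_k$ be the cycle at time $n_k$, and put
$$H_k=H(\gamma_k),\qquad y_k=X_{n_k}.$$
Let $\mathcal F_k$ be generated by $o$, $H_k$ and $T\cap H_k$.

**Lemma 5.** For $k\ge1$ the following hold.

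1. We have $\operatorname{int}\gamma_k\supset\operatorname{int}\gamma_{k-1}\cup\{f_{k-1}\}$. The steps between $n_{k-1}$ and $n_k$ use distinct directed edges, with left faces in $\operatorname{int}\gamma_k\setminus\operatorname{int}\gamma_{k-1}$. Hence no directed edge is used twice. The walk stays in $H_k$ until $n_k$, and on or outside $\gamma_k$ afterwards.
2. At positive times other than $n_1,n_2,\dots$, the cycle does not surround $0$.
3. Every vertex of $\gamma_k$ lies in $H_{k-1}$ or on a $T$-path from a vertex of $f_{k-1}$ to $H_{k-1}$.
4. $T\cap H_k$ is a spanning tree of $H_k$. Given $\mathcal F_k$, the rest of $T$ is the UST of the lattice with $H_k$ contracted.

*Proof.* For $k\ge 2$, at time $n_{k-1}$ the component behind the last side $v_3v_0$ is $\operatorname{int}\gamma_{k-1}$. It is finite, so the step of type (C) comes before that side. Parts 1 and 2 now follow from Lemma 4, since all cycles arising during a filling lie on or inside the cycle being filled.

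For part 4, we check that the initial rotor at each $u\in H_k$ is an edge of $H_k$. If the walker has not yet left $u$, this is the current rotor, and the claim is clear. Otherwise the initial rotor is a side of the face to the left of the first exit from $u$, and that face is in $\operatorname{int}\gamma_k$. So $T\cap H_k$ spans $H_k$.

The evolution until $n_k$ depends only on these rotors. Given $o$, an event $\{H_k=H,\ T\cap H=S\}$ is therefore either empty or equal to $\{S\subset T\}$. The Markov property gives the conditional law.

For part 3, $\gamma_k$ is the fundamental cycle of a side of $f_{k-1}$ in the tree at time $n_{k-1}$. The rotor paths from the ends of that side follow $T$ until they reach $H_{k-1}$, and then stay in it. ∎

## 4. Laps and winding

The *ray* is the infinite path of $T$ from $o$. Let $\theta_T(R)$ be its change of argument until it first reaches $\partial B_R$. Reflection in the line through $0$ and $o$ shows that the processes $\theta_T$ and $-\theta_T$ have the same law.

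Let $p_k$ be the vertex where the ray, followed from infinity, first meets $H_k$. Call $k\ge1$ a **lap** if $p_k=y_k$. Define
$$I_k=\mathbf 1\{p_k=y_k\},\qquad K_k=\sum_{j=1}^kI_j,\qquad N(R)=\sum_{k\ge1}I_k\,\mathbf 1\{\gamma_k\subset B_R\}.$$

**Lemma 6.**

(a) For $R\ge1$, $\ |\theta_X(R)-\theta_T(R)-2\pi N(R)|\le3\pi$.

(b) There are $\mathcal F_k$-measurable integers $m_k$ with $K_k\le m_k\le K_k+1$.

*Proof.* Write $w(\alpha)$ for the change of argument along a path $\alpha$. We use one topological fact. Let $\alpha$ be a simple arc in a closed Jordan domain, avoiding the interior point $0$, with both ends on the boundary. If $\beta$ is a boundary arc with the same ends, then
$$|w(\alpha)-w(\beta)|\le2\pi.\tag{4}$$
Indeed, pushing $\beta$ slightly outwards turns the two arcs into a Jordan curve.

Let $\Gamma_n(z)$ be the rotor path from $z$ to $X_n$ at time $n$, and append to it the step $X_n\to X_{n+1}$. If $X_{n+1}\notin\Gamma_n(z)$, the result is $\Gamma_{n+1}(z)$. Otherwise the result is $\Gamma_{n+1}(z)$ followed by the new cycle. The second case occurs exactly when the rotor path from $z$ first meets the new cycle at $X_{n+1}$.

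Say that $k$ *counts for* $z$ if $y_k\in\Gamma_{n_k-1}(z)$. Let $\kappa_n(z)$ be the number of such $k$ with $n_k\le n$. By Lemma 5(2),
$$w(X[0,n])=w(\Gamma_n(z))-w(\Gamma_0(z))+2\pi\kappa_n(z).\tag{5}$$
If $z$ is on or outside $\gamma_k$, then $k$ counts for $z$ exactly when the $T$-path from $z$ to $o$ first meets $H_k$ at $y_k$.

(a) Let $n$ be the last integer time before $X$ first reaches $\partial B_R$. Let $q$ be the last vertex of the ray before it first reaches $\partial B_R$. Up to time $n$, the rotor path from $q$ uses only visited vertices and vertices of the ray between $q$ and $o$, so it stays in $B_R$. Hence every $k$ counted by $\kappa_n(q)$ has $\gamma_k\subset B_R$.

Conversely, suppose $\gamma_k\subset B_R$. Then $n_k\le n$. By Lemma 5(4), the ray beyond $q$ avoids $H_k$, so $k$ counts for $q$ exactly when it is a lap. Thus $\kappa_n(q)=N(R)$.

By (5), $\theta_X(R)-\theta_T(R)-2\pi N(R)$ is the winding of $\Gamma_n(q)$ extended at both ends to $\partial B_R$. If the two ends differ, apply (4) with the shorter arc of the circle to get the bound $3\pi$. If they coincide, the winding is $0$ or $\pm2\pi$.

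(b) Put $m_k=\max_{p\in\gamma_k}\kappa_{n_k}(p)$. This is $\mathcal F_k$-measurable, and $K_k=\kappa_{n_k}(p_k)$. For $p,p'\in\gamma_k$, identity (5) gives
$$2\pi\big(\kappa_{n_k}(p)-\kappa_{n_k}(p')\big)=w(\alpha)-w(\beta),$$
where $\alpha$ is the $T$-path from $p$ to $p'$ and $\beta$ is an arc of $\gamma_k$ with the same ends. Since $\alpha\subset H_k$, (4) finishes the proof. ∎

## 5. The mean number of laps

For an undirected simple cycle $\gamma$ and an edge $e\in\gamma$, put
$$\mu(\gamma)=\mathbb P(\gamma\setminus e\subset T).$$
This does not depend on $e$. We regard $\mu$ as a translation-invariant measure on cycles. Let $\mathcal S$ be the set of cycles surrounding $0$.

**Lemma 7.** For every $\gamma\in\mathcal S$, $\ \mathbb P(\gamma=\gamma_k\text{ for some lap }k)=\mu(\gamma)$.

*Proof.* Fix $o$, put $H=H(\gamma)$ and fix $y\in\gamma$. Every spanning tree of $H$ has the same probability $b$ of being contained in $T$. Let $M$ be the number of ways to choose rotors strictly inside $\gamma$ so that they lead to $\gamma$. Then $\mu(\gamma)=Mb$.

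Call a spanning tree of $H$ *successful* if, used as $T\cap H$, it leads to $(\gamma_k,y_k)=(\gamma,y)$ for some $k$. Map a successful tree to the interior rotors at time $n_k$. We claim that this is a bijection onto the $M$ choices.

It is injective because steps can be reversed. If two different trees gave the same final state on $H$, one trajectory would be a proper final segment of the other. The longer one would use the edge $o\to X_1$ twice.

For surjectivity, take any of the $M$ choices, direct $\gamma$ clockwise and put the walker at $y$. By Lemma 4 the walker reverses $\gamma$, returns to $y$ and restores the interior rotors. On the way it uses the edge out of $o$ with face $0$ on its left. Just before that step, the rotors on $H\setminus\{o\}$ form a successful tree with the required image.

Therefore
$$\mathbb P\big((\gamma_k,y_k)=(\gamma,y)\text{ for some }k\big)=Mb=\mu(\gamma)\qquad\text{for every }y\in\gamma.$$
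Given this event, the law of the ray's entry point into $H$ does not depend on $y$, by Lemma 5(4). Multiply by the probability that the entry point is $y$, and sum over $y$. ∎

**Lemma 8.** For every face $z$, $\ \mu\{\gamma\in\mathcal S:z\notin\operatorname{int}\gamma\}=a(z)$. For $r\ge1$, both
$$\mu\{\gamma\in\mathcal S:\gamma\subset B_r\}\quad\text{and}\quad\mu\{\gamma\in\mathcal S:\gamma\cap B_r\ne\emptyset\}$$
equal $\frac1{2\pi}\log r+O(1)$.

*Proof.* Define $\mu_\Lambda$ using $T_\Lambda$. By duality, $\tau\mu_\Lambda(\gamma)$ counts the two-component forests of the dual graph $\Lambda^*$ in which the component avoiding the outer face is $\operatorname{int}\gamma$. With $G$ the Green function killed at the outer face, this gives
$$\mu_\Lambda\{\gamma:z,z'\in\operatorname{int}\gamma\}=G(z,z').\tag{6}$$

*Large cycles.* Let $\nu\neq0$ be a signed measure of total mass zero on the faces in $B_r$. By (6),
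$$\sum_\gamma\mu_\Lambda(\gamma)\,\nu(\operatorname{int}\gamma)^2\longrightarrow\mathcal E(\nu):=-\sum_{z,z'}\nu(z)\nu(z')a(z-z').$$
Give each two-component forest of $\Lambda^*$ probability proportional to $\nu(\operatorname{int}\gamma)^2$. This is the determinantal measure of the subspace $\{\nabla\phi:\sum\nu\phi=0\}$. Indeed, append the row $\nu$ to the reduced incidence rows of an edge set of the appropriate size. The determinant is $\pm\nu(\operatorname{int}\gamma)$ if the set is such a forest, and zero otherwise.

The space of all gradients gives the UST. By domination, we can realize the forest as $T_\Lambda^*$ minus one edge $e^*$. Then $\gamma$ is the fundamental cycle of $e$ in $T_\Lambda$. Since $\nu(\operatorname{int}\gamma)\ne0$, the edge $e^*$ lies on a dual tree path between two faces of $B_r$. Apply (1) to $T^*$ and then to $T$, with intermediate radius $\sqrt{rR}$. This gives
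$$\limsup_\Lambda\sum_{\gamma\not\subset B_R}\mu_\Lambda(\gamma)\,\nu(\operatorname{int}\gamma)^2\le C\,\mathcal E(\nu)\,(r/R)^c.\tag{7}$$
By Fatou's lemma the same bound holds for $\mu$.

*The exact formula.* By (6), the cycles surrounding $0$ but not $z$ have $\mu_\Lambda$-mass $G(0,0)-G(0,z)$, which tends to $a(z)$. By (7) with $\nu=\delta_0-\delta_z$, no mass escapes to infinity.

*Lower bound for cycles inside $B_r$.* Let $\nu_i$ be the uniform probability on the faces in $B_{2^i}$, so that $\nu_0=\delta_0$. The asymptotics of $a$ give $\mathcal E(\nu_i-\nu_{i+1})\le C$. For $\gamma\in\mathcal S$ put
$$u_m(\gamma)=1-\nu_m(\operatorname{int}\gamma)=\sum_{i<m}(\nu_i-\nu_{i+1})(\operatorname{int}\gamma).$$
The exact formula, and (7) with Minkowski's inequality, give respectively
$$\sum_{\gamma\in\mathcal S}\mu(\gamma)u_m(\gamma)=\tfrac1{2\pi}\log2^m+O(1),\qquad \sum_{\gamma\in\mathcal S,\ \gamma\not\subset B_R}\mu(\gamma)u_m(\gamma)^2\le C(2^m/R)^c.\tag{8}$$
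If $16R\le2^m<32R$, then $u_m\ge\frac12$ on cycles inside $B_{2R}$. So the cycles of $\mathcal S$ inside $B_{2R}$ but not inside $B_R$ have mass at most $C$.

Now choose $m$ with $r/2<2^m\le r$. Cauchy–Schwarz on each dyadic scale gives
$$\sum_{\gamma\in\mathcal S,\ \gamma\not\subset B_r}\mu(\gamma)u_m(\gamma)\le C\sum_{j\ge0}2^{-cj/2}\le C.$$
Since $u_m\le1$, the first part of (8) gives the lower bound.

*Upper bound for cycles meeting $B_r$.* Such a cycle leaves some face of $B_{r+1}$ outside. Apply the equality in (3) to $\Lambda^*$, with $A=\{0\}$ and $V$ the faces in $B_{r+1}$, and let $\Lambda$ grow. We obtain
$$\mu\{\gamma\in\mathcal S:\gamma\cap B_r\ne\emptyset,\ z\notin\operatorname{int}\gamma\}\le\mathbb E\big[G_{\{0\}}(z,z)-G_{A'}(z,z)\big],$$
where $A'$ is the union of the $T^*$-paths from $V$ to $0$. Stopping a random walk on $A'$ bounds the integrand by $\max_{u\in A'}G_{\{0\}}(u,u)=\max_{u\in A'}2a(u)$. This is integrable by (1).

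As $z\to\infty$, the right side therefore tends to $\mathbb E\operatorname{cap}A'$. By (1) and (2), this is at most $\frac1{2\pi}\log r+C$. ∎

**Proof of Theorem 2.** Lemmas 7 and 8 give $\mathbb EN(R)=\frac1{2\pi}\log R+O(1)$. For fixed $R$, the variable $\theta_T(R)$ is bounded and symmetric, so it has mean zero. Apply Lemma 6(a). ∎

## 6. Laps occur with high probability

A large mean could come from rare events, which a scaling limit would not see. We exclude this by showing that the cycles cannot grow much without laps.

**Lemma 9.** For $k\ge1$,
$$\mathbb E[\operatorname{cap}H_{k+1}-\operatorname{cap}H_k\mid\mathcal F_k]\le\mathbb E[5I_k+I_{k+1}\mid\mathcal F_k].$$

*Proof.* Condition on $\mathcal F_k$ and write $g=g_{H_k}$. The vertices $v_0=y_k$ and $v_3$ of $f_k$ lie on $\gamma_k$. Let $A'$ be the union of $H_k$ and the $T$-paths from $v_1,v_2$ to $H_k$. By Lemma 5(3), $\operatorname{cap}H_{k+1}\le\operatorname{cap}A'$.

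Apply (3) in boxes, let the box grow, and then let $z\to\infty$ using Fatou's lemma. This bounds the left side of the lemma by $g(v_1)+g(v_2)$.

By Wilson's algorithm, the $T$-path from $z$ enters $H_k$ along a given edge $v\to u$ with probability $G_{H_k}(z,v)$. Since $T$ is one-ended, the ray does so with probability $g(v)$. There are three cases.

*Suppose $v_1\notin H_k$.* Entry along $v_1\to v_0$ makes $k$ a lap, so $g(v_1)\le\mathbb E[I_k\mid\mathcal F_k]$. Harmonicity at $v_1$ gives $g(v_2)\le4g(v_1)$.

*Suppose $v_1\in H_k$ and $v_2\notin H_k$.* With probability $g(v_2)$ the ray enters along $v_2\to v_3$. On this event $v_2v_3$ is a tree edge, so it is not the side of type (C). Nor is $v_0v_1$, since its cycle would then have all its vertices in $H_k$ and would separate $v_2$ from infinity.

So the side of type (C) is $v_1v_2$, and $y_{k+1}=v_2$. The vertices of $\gamma_{k+1}$ lie in $H_k\cup\{v_2\}$, which the ray first meets at $v_2$. Hence $k+1$ is a lap, and $g(v_2)\le\mathbb E[I_{k+1}\mid\mathcal F_k]$.

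*Suppose $v_1,v_2\in H_k$.* Then $g(v_1)=g(v_2)=0$. ∎

**Proposition 10.** For $1\le r<R$ and every integer $h\ge1$,
$$\mathbb P\big(N(R)-N(r)<h\big)\le\frac{Ch}{\log(R/r)},\tag{9}$$
$$\mathbb P\big(\text{no }\gamma_k\text{ lies in }B_R\setminus B_r\big)\le\frac C{\sqrt{\log(R/r)}}.\tag{10}$$

*Proof.* We may assume that $R/r$ is large. Let $\sigma$ be the first $k\geq1$ with $\gamma_k\not\subset B_r$. Let $\sigma'$ be the first $k>\sigma$ with $m_k\ge m_\sigma+h+1$. Both are stopping times.

Lemma 6(b) gives $K_k-K_\sigma\le h+1$ for $\sigma\le k<\sigma'$. So there are at most $h+3$ laps in $[\sigma,\sigma']$. Summing Lemma 9 over $\sigma\le k<\sigma'$ gives
$$\mathbb E[\operatorname{cap}H_{\sigma'}-\operatorname{cap}H_\sigma]\le6(h+3).$$
In particular $\sigma'<\infty$ almost surely, because $\operatorname{cap}H_k\to\infty$.

By Lemma 5(3), the vertices of $\gamma_\sigma$ lie on $T$-paths from $B_{r+2}$ to $o$. By (1), $\gamma_\sigma\subset B_{\sqrt{rR}}$ except with probability $C(r/R)^c$. If this inclusion holds and $\gamma_{\sigma'}\not\subset B_R$, then by (2) the capacity has increased by at least $\frac1{4\pi}\log(R/r)-C$. Markov's inequality gives
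$$\mathbb P(\gamma_{\sigma'}\not\subset B_R)\le Ch/\log(R/r).$$
When $\gamma_{\sigma'}\subset B_R$, we have $N(R)-N(r)\ge K_{\sigma'}-K_\sigma\ge h$. This proves (9).

By Lemmas 7 and 8, the expected number of laps whose cycle meets $B_r$ without lying inside it is at most $C$. So the probability in (10) is at most $Ch/\log(R/r)+C/h$. Take $h=\lceil\sqrt{\log(R/r)}\,\rceil$. ∎

## 7. Proof of Theorem 1

Let $\eta$ be a scaling limit along $\delta_j$. If some $\gamma_k$ lies in $B_R\setminus B_r$, then by Lemma 5(1) the walk never enters $B_r$ after leaving $B_R$. The bound (10) depends only on $R/r$. Passing to the limit and letting $r\to0$ shows that almost surely $\eta$ never returns to $0$ after leaving it.

The time at which $\eta$ first hits $\partial B_R$ is monotone in $R$. It is therefore almost surely continuous at $R$, for all but countably many $R$. Fix two such radii $r<R$, and put
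$$\Theta_j=\theta_X(R/\delta_j)-\theta_X(r/\delta_j).$$
Define $L_j$ and $N_j$ in the same way from $\theta_T$ and $N$. Then $\Theta_j$ converges in law to the winding $\Theta$ of $\eta$ between the two hitting times. By (9), we can choose $R/r$ so large that $\mathbb P(N_j\ge8)\ge\frac12$ for all large $j$.

Lemma 6(a) gives $|\Theta_j-L_j-2\pi N_j|\le6\pi$. Since $N_j\ge0$, the variables $L_j$ are tight from above. They are symmetric, hence tight, and so the $N_j$ are tight too. Pass to a joint subsequential limit $(\Theta,L,N)$. Then $L$ is symmetric, and
$$N\ge0,\qquad\mathbb EN\ge4,\qquad\Theta\ge L+2\pi N-6\pi.$$

Suppose that $\eta$ is mirror symmetric, so that $\Theta$ is symmetric. Let $\psi_b(x)=\max(-b,\min(x,b))$. This function is odd, nondecreasing and 1-Lipschitz. Hence
$$\mathbb E\big[\psi_b(L+2\pi N)-\psi_b(L)\big]\le\mathbb E\psi_b(\Theta)+6\pi-\mathbb E\psi_b(L)=6\pi.$$
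The integrand is nonnegative and tends to $2\pi N$ as $b\to\infty$. Fatou's lemma gives $\mathbb EN\le3$, a contradiction. ∎

## 8. Proof of Theorem 3

### 8.1 The diameter bound and the lower bound

By stationarity, extend the walk and its rotors to negative times. We may assume $\lambda\ge16$. Put $R=\lambda\sqrt t/2$, $r=\sqrt{\lambda t}$ and $\ell=\lfloor\lambda\rfloor-1$.

Suppose some $\gamma_k$ lies in $B_R\setminus B_r$. Steps are injective, so the $4|\operatorname{int}\gamma_k|\ge\lambda t$ steps before $n_k$ are the filling of $\gamma_k$ from Lemma 4. They stay in $B_R$. If also $\operatorname{diam}X[0,t]\ge2R$, then $n_k<t$, and the event
$$E=\{\operatorname{diam}X[-\ell t,0]<2R\le\operatorname{diam}X[0,t]\}$$
occurs. The time shifts of $E$ by $0,t,\dots,\ell t$ are disjoint, so $\mathbb P(E)\le1/(\ell+1)$. Together with (10), this proves the diameter bound.

Now fix $\lambda$ so that this bound is at most $\frac14$, and put $d=\mathbb E|X_t-X_0|$. Let $J$ be a positive integer. By stationarity and Markov's inequality, each $n<Jt$ satisfies $|X_n-X_0|\le\lambda\sqrt t+4Jd$ with probability at least $\frac12$. Each vertex is visited at most four times, so
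$$Jt/2\le C(\lambda\sqrt t+4Jd)^2.$$
Taking $J$ to be a large constant gives $d\ge c\sqrt t$, and hence the lower bound.

### 8.2 The contour of the tree

Call a directed edge $(v,u)$ a *corner*, located at $v$ and belonging to the face on its left. The *contour* of a tree $S$ moves between corners as follows. If $vu\notin S$, it goes from $(v,u)$ to the next edge clockwise at $v$. If $vu\in S$, it goes to the edge following $(u,v)$ clockwise at $u$. For a one-ended spanning tree it visits every corner once. A *run* is a sequence of consecutive corners.

**Lemma 11.** For all $m,\lambda\ge1$, the run of $m$ corners of the contour of $T$ from a given corner has diameter at least $\lambda\sqrt m$ with probability at most $Ce^{-c\lambda}$.

*Proof.* Holden and Sun [4] proved that the contour, with space scaled by $s$ and time by $s^2$, converges locally uniformly in law to a continuous curve as $s\to\infty$.

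Call a box $Q$ of side $s$ *bad* if it contains a run of at most $\varepsilon s^2$ corners with diameter at least $s/4$. The run between two corners is enclosed by the paths joining them in $T$ and $T^*$. So by (1), the contour time needed to cover $Q$, divided by $s^2$, is tight. It follows that $\mathbb P(Q\text{ bad})\le p(\varepsilon)$ uniformly in $s$, where $p(\varepsilon)\to0$ as $\varepsilon\to0$.

Condition on the edges outside the concentric box of side $Ms$. The tree inside is stochastically between the wired and free USTs of that box. Under both, an edge touching $Q$ has probability $\frac12+O((Ms)^{-2})$. For the wired tree this follows from the Dirichlet principle, by cutting off the dipole potential of the edge, which is $O(1/|x|)$ with gradient $O(1/|x|^2)$. For the free tree it follows by duality.

Sum over the edges touching $Q$ in a monotone coupling. The conditional probability that $Q$ is bad is then at most $p(\varepsilon)+CM^{-2}$.

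Tile the plane by blocks of side $Ms$. Centre $O(M)$ boxes of side $s$ along the boundary of each block, at spacing $s/4$, and call the block bad if one of them is bad. Given the edges at distance more than $2Ms$ from it, a block is bad with probability at most $CM(p(\varepsilon)+M^{-2})$. This is as small as we wish if we choose first $M$ and then $\varepsilon$.

Take $s=\lceil\sqrt{m/\varepsilon}\,\rceil$ and $\lambda$ large. A run as in the lemma makes every block it meets bad. It therefore gives a self-avoiding chain of at least $c\lambda$ bad blocks from a fixed block. A fixed fraction of these blocks are well separated, and there are at most $8^j$ chains of length $j$. A union bound finishes the proof. ∎

### 8.3 The upper bound

Let $S_n$ be the tree of the state at time $n$. For a large constant $M$, take
$$R\ge2M\sqrt t\log t,\qquad m=\lfloor R^2/(M\log t)^2\rfloor\ge2t.$$
Let the *window* $W_n$ be the run of $m$ corners of the contour of $S_n$ starting at $(X_n,X_{n+1})$. We show that a large displacement forces the whole window to be replaced, and that this is unlikely.

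Let $\mathcal G$ be the event that, for all $n\le t$, every run of $m$ corners of $S_n$ starting at $X_n$ or at a neighbour has diameter less than $R/10$. Stationarity and Lemma 11 give $\mathbb P(\mathcal G^c)\le Ct^{-2}$.

*Splitting time into moves.* Starting from time $0$, split $[0,t]$ into moves. A step that creates a clockwise cycle, together with its filling, is one move if the filling ends by time $t$. Every remaining step is a move by itself.

A move of duration $j$ that is a tree step or a completed filling preserves the tree and advances the window by $j$ corners. Call the other moves *swaps*. By Section 3, the swaps first create the cycles $\gamma_k$ with $n_k\le t$. They then create nested clockwise cycles, on or inside each of which the walker remains until time $t$.

Call a cycle *small* if its diameter is less than $R/10$. Let $s'$ be the last $n_k\le t$ with $\gamma_k$ small, or $0$ if there is none. Let $s''$ be the start of the first swap creating a small clockwise cycle, or $t$ if there is none. Then $|X_{s'}-X_0|$ and $|X_t-X_{s''}|$ are less than $R/10$, and no swap between $s'$ and $s''$ creates a small cycle. On $\mathcal G\cap\{|X_t-X_0|\ge R\}$, the windows $W_{s'}$ and $W_{s''}$ are disjoint.

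*The effect of a swap.* Consider a swap from $v=X_n$ to $u=X_{n+1}$ creating a cycle $\gamma$ that is not small. Let $Z=\{z:u\in\Gamma_n(z)\}$. The swap detaches the subtree $Z$ and reattaches it by the edge $uv$, so $S_n-Z=S_{n+1}-Z$.

The corners of $W_n$ outside $Z$ form a run of the contour of this common tree, starting at $(v,u)$. Those of $W_{n+1}$ form a run starting one corner later. Hence
$$|W_n\setminus W_{n+1}|\le1+8\,\#\{z\in Z:z\text{ has a corner in }W_n\cup W_{n+1}\}.\tag{11}$$

Let $\mathcal C(z)$ be the set of cycles that are not small, come within distance $R$ of $z$, and surround at least $m/4$ faces within distance $R$ of $z$. The corners inside $\gamma$ form a run of $S_n$ starting at $v$ or $u$, with diameter at least $R/10$. On $\mathcal G$ this run has more than $m$ corners, and its first $m$ corners lie within $R/10$ of its start. So $\gamma\in\mathcal C(z)$ for every $z$ counted in (11).

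For any $n$, let $Y_n$ be the number of $z$ such that $X_{n+1}\in\Gamma_n(z)$ and the cycle at time $n+1$ belongs to $\mathcal C(z)$. Summing over the moves between $s'$ and $s''$ gives
$$m\le t+8\sum_{n<t}Y_n\qquad\text{on }\mathcal G\cap\{|X_t-X_0|\ge R\}.\tag{12}$$

*The mean of $Y_n$.* Let $h_\gamma(z,u)$ be the probability that simple random walk from $z$ first hits $\gamma$ at $u$. Translate the stationary state so that the walker is at a fixed vertex $u$. Each orientation of a cycle $\gamma\ni u$ then has probability $\mu(\gamma)/4$. By Wilson's algorithm,
$$\mathbb EY_n=\frac12\sum_z\ \sum_{\gamma\in\mathcal C(z),\ \gamma\ni u}\mu(\gamma)h_\gamma(z,u)=\frac12\,\mu(\mathcal C(o)).$$
For the second equality, translate $z$ to $o$ and sum over $u$.

Each cycle in $\mathcal C(o)$ surrounds at least $m/4$ of the $O(R^2)$ faces within distance $R$ of $o$. It comes within $2R$ of each such face and is not contained in the disc of radius $R/20$ about it. By Lemma 8, the cycles surrounding a given face with these two properties have mass at most $C$. So $\mathbb EY_n\le CR^2/m$.

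By (12) and Markov's inequality,
$$\mathbb P(|X_t-X_0|\ge R)\le Ct^{-2}+\frac{CtR^2}{m^2}\le Ct^{-2}+\frac{Ct(\log t)^4}{R^2}.$$
Since $|X_t-X_0|\le t$, it suffices to integrate against $2R\,dR$ up to $R=t$. The range $R<2M\sqrt t\log t$ contributes at most $Ct(\log t)^2$, and the rest contributes at most $Ct(\log t)^5$. ∎
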